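\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}^{d-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ddt}{\frac{d}{dt}}
\allowdisplaybreaks

\begin{document}

\title[Regularity of multiphase mean curvature flow]{Regularity of multiphase mean curvature flow at junctions of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a partition evolving by multiphase mean curvature flow, three phases typically meet in codimension two, four phases in codimension three, and so on. Weak solutions exist for all times, but their regularity theory has been confined to smooth interfaces and triple junctions.

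We prove an $\eps$-regularity theorem at all of these junctions, in every dimension: A weak solution close to the static cone in which $m+1$ phases meet at equal angles is a $C^{1,\alpha}$ deformation of that cone. In three dimensions this includes the quadruple points and gives a parabolic counterpart of Taylor's theorem on soap films. For $m\geq4$ the result appears to be new even for area-minimizing partitions.

The proof rests on an identity between Huisken's Gaussian area and the relative energy defined by a constant calibration. The Gaussian multi-bubble inequality provides the points at which this identity is applied.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns partitions of $\R^d$ whose interfaces $I_{i,j}$ evolve by multiphase mean curvature flow with equal surface tensions,
\begin{equation}\label{eq:MCF}
V_{i,j}=H_{i,j}\quad\text{on }I_{i,j},\qquad \n_{i,j}+\n_{j,k}+\n_{k,i}=0\quad\text{where phases $i,j,k$ meet}.
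\end{equation}
Here $V_{i,j}$, $H_{i,j}$ and $\n_{i,j}$ are the normal velocity, the mean curvature and the unit normal. The model for a point at which $m+1$ phases meet, $1\leq m\leq d$, is the Voronoi partition of $m+1$ equidistant points. We call it a \emph{simplex cone of order $m$}. In $\R^3$ these cones are the plane, the triple line, and the tetrahedral junction found at the corners of a grain in a polycrystal. We show that a weak solution of \eqref{eq:MCF} is a classical one wherever it is close to a simplex cone of any order.

The gap between weak and classical solutions is a central issue in the theory of \eqref{eq:MCF}. Global weak solutions have been constructed by Kim and Tonegawa \cite{KimTonegawa} and by Stuvard and Tonegawa \cite{ST}. Weak solutions also arise as limits of vectorial Allen-Cahn equations, see Laux and Simon \cite{LauxSimon} and Laux and Takasao \cite{LauxTakasao}. The finer results, however, take a classical solution as their input. This is the case for the weak-strong uniqueness theorems of Fischer, Hensel, Laux, and Simon \cite{FHLS} and of Hensel and Laux \cite{HenselLaux}, and for the convergence rates for the vectorial Allen-Cahn equation of Fischer and Marveggio \cite{FM}. The classical solutions in these works are planar networks \cite{BronsardReitich,MNPS} or double bubbles \cite{DGK}, so at most three phases meet at a point.

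In the stationary case, regularity at triple lines and quadruple points of soap films in $\R^3$ is the theorem of Taylor \cite{Taylor}. In higher dimensions, junctions of order two were treated by Simon \cite{Simon} and junctions of order three by Colombo, Edelen, and Spolaor \cite{CES}. For the flow, order one is Brakke's regularity theorem \cite{Brakke,KasaiTonegawa,Tonegawa}. Order two is due to Tonegawa and Wickramasekera \cite{TW} in the plane, to Schulze and White \cite{SchulzeWhite} for smooth flows with triple edges and their limits, and to Stuvard and Tonegawa \cite{ST2} for weak multiphase flows in any dimension. We know of no corresponding theorem for flows at quadruple points, and of none for junctions of order $m\geq4$ even in the stationary case.

Our starting point is the relative energy of \cite{FHLS,FM}, which we turn from a tool for stability into a tool for regularity. If $a_i$ are the vertices of a regular simplex with unit edges, we consider the nonnegative measure
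\[
e_t=\mu_t-\sum_i a_i\cdot\nabla\chi_i(\cdot,t).
\]
Here $\mu_t$ is the interface energy and the $\chi_i$ are the indicator functions of the phases. The $a_i$ form the paired calibration of Lawlor and Morgan \cite{LawlorMorgan}. We observe that the Gaussian area of $\mu_t$ differs from that of the cone by exactly the Gaussian integral of $e_t$ minus a bulk error. Huisken's monotonicity formula \cite{Huisken} therefore controls the relative energy at all scales around any point whose density is at least that of the cone. No parametrization of the interfaces is needed for this.

The overall scheme is Simon's blow-up method \cite{Simon}, which requires many such points of high density. In \cite{Simon,CES} they are found by using that the cones of smaller density are understood, which is not the case for large $m$. We obtain them instead from the Gaussian multi-bubble theorem of Milman and Neeman \cite{MilmanNeeman} and Brouwer's theorem. The linearized problem is handled by a Bochner identity in the manner of Bakry and \'Emery \cite{BakryEmery}; computations of this type on clusters also appear in \cite{MilmanNeeman}.

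{\bf Notation.} For $X=(x,t)$ we set $Q_r(X):=B_r(x)\times(t-r^2,t)$ and $Q_r:=Q_r(0,0)$. We abbreviate $Q^\theta:=B_{1-\theta}\times(-1+\theta,-\theta)$. The parabolic distance is $|X-X'|:=|x-x'|+|t-t'|^{1/2}$. By $\|g\|_{C^{1,\alpha}(O)}$ we mean the least $L$ such that for each $X\in O$ there is an affine function $P_X$ of the space variable with
\[
|g(X)|+|\nabla P_X|\leq L,\qquad |g(X')-P_X(x')|\leq L|X-X'|^{1+\alpha}\quad\text{for all }X'\in O.
\]
Differential inequalities in time are understood in integrated form. Constants $c,C>0$ depend only on $d$ and on parameters fixed in the context. They never depend on the number of phases.

\section{Main Results}

Let $\Omega\subset\R^d$ be open, $d\geq2$. By a \emph{weak flow} on $\Omega$ and a time interval we mean a pair $(\chi,\mu)$ with the following properties.
\begin{itemize}
\item[(A1)] The functions $\chi_1,\ldots,\chi_N$ take values in $\{0,1\}$, sum to one, and are continuous in time with values in $L^1_{loc}$. The phases $E_i(t):=\{\chi_i(\cdot,t)=1\}$ have locally finite perimeter. We write $I_{i,j}:=\partial^*E_i\cap\partial^*E_j$, and $\n_{i,j}$ for the unit normal pointing from $E_i$ to $E_j$.
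\item[(A2)] The Radon measures $\mu_t$ form an integral Brakke flow. That is, they are locally uniformly bounded, for almost every $t$ the measure $\mu_t$ is the weight of an integral $(d-1)$-varifold with mean curvature vector $H\in L^2_{loc}(d\mu_t\,dt)$, and
\[
\ddt\int\varphi\,d\mu_t\leq\int\partial_t\varphi-\varphi|H|^2+H\cdot\nabla\varphi\,d\mu_t
\]
for all $\varphi\geq0$ of class $C^1$ with compact support in space.
\item[(A3)] At every time, $\sum_{i<j}\Ha\llcorner I_{i,j}\leq\mu_t$.
\item[(A4)] The phases are transported by $H$: For all $\varphi$ of class $C^1$ with compact support in space,
\[
\ddt\int\chi_i\varphi\,dx=\int\chi_i\partial_t\varphi\,dx+\sum_{j\neq i}\int_{I_{i,j}}\varphi\,H\cdot\n_{i,j}\,d\Ha .
\]
\end{itemize}
Stuvard and Tonegawa \cite{ST} proved that such a flow exists for all $t\geq0$, starting from any partition of $\R^d$ into finitely many open sets whose complement is countably rectifiable with finite $\Ha$ measure. Every stationary partition is a time-independent weak flow. Limits of the Allen-Cahn equation are discussed in Remark~\ref{rem:AC}.

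\begin{definition}[Simplex cones and excess]
A \emph{simplex cone of order $m\in\{1,\ldots,d\}$} consists of a set $J$ of $m+1$ phases and affine functions $\ell_1,\ldots,\ell_N$ with gradients $a_i:=\nabla\ell_i$ such that
\[
\ell_i=0\ \text{ for }i\notin J,\qquad\sum_{i\in J}\ell_i=0,\qquad|a_i-a_j|=1\ \text{ for distinct }i,j\in J.
\]
We set $M:=\max_i\ell_i$, $\vartheta_i:=M-\ell_i$ and $\xi_{i,j}:=a_j-a_i$. For indices in $J$, the cone has the cells $\{\vartheta_i=0\}$, the faces $F_{i,j}:=\{\vartheta_i=\vartheta_j=0\}$, and the triple junctions $F_{i,j,k}:=F_{i,j}\cap F_{j,k}$. Its \emph{spine} is the $(d-m)$-plane $S:=\{\ell=0\}$. We denote the partition into cells by $\chi^\ell$ and the area measure of the faces by $\mu^\ell$.

For a weak flow we define $\vartheta_\chi:=\sum_i\chi_i\vartheta_i$ and
\[
e_t:=\mu_t-\sum_{i<j}\xi_{i,j}\cdot\n_{i,j}\,\Ha\llcorner I_{i,j}\ \geq0 .
\]
The \emph{excess} in a ball is
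\[
\E_t(B_r(x)|\ell):=r^{1-d}e_t(B_r(x))+r^{-1-d}\int_{B_r(x)}\vartheta_\chi\,dx,
\]
and $\E(Q_r(X)|\ell)$ is its supremum over the times of the cylinder.
\end{definition}

\begin{definition}[Regular points]
Functions $f=(f_i)_{i\in J}$ \emph{describe} a weak flow on an open subset of space-time if the following holds there.
\begin{itemize}
\item[i)] Both $f$ and $\nabla f$ are continuous, and the $\nabla f_i$ are affinely independent.
\item[ii)] At each time, $\chi_i=1$ almost everywhere on the set where $f_i$ is the unique largest component of $f$.
\item[iii)] For almost every $t$, $\mu_t$ is the area measure of the set where the largest component is not unique.
\item[iv)] The normals $\n_{i,j}=\nabla(f_j-f_i)/|\nabla(f_j-f_i)|$ satisfy the angle condition in \eqref{eq:MCF} wherever $f_i=f_j=f_k$ is the largest value.
\end{itemize}
A point is \emph{regular} if near it the flow is described by some $f\in C^{1,\alpha}$, $\alpha>0$, where we allow $|J|=1$. Otherwise it is \emph{singular}.
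\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is $\alpha=\alpha(d)\in(0,1)$, and for every $\theta\in(0,\frac14)$ there are $\eps_0>0$ and $C<\infty$ depending only on $d$ and $\theta$, with the following property. Let $(\chi,\mu)$ be a weak flow in $Q_1$, and let $\ell$ be a simplex cone of any order whose spine contains the origin. If
\[
\E(Q_1|\ell)\leq\eps^2\qquad\text{for some }\eps\in(0,\eps_0],
\]
then the flow is described in $Q^\theta$ by functions $(f_i)_{i\in J}$ with
\[
\max_{i\in J}\|f_i-\ell_i\|_{C^{1,\alpha}(Q^\theta)}\leq C\eps .
\]
\end{theorem}

Equivalently, $\chi(x,t)=\chi^\ell(\Phi(x,t))$ for the map $\Phi:=x+2\sum_{i\in J}(f_i-\ell_i)a_i$, which is $C\eps$-close to the identity in $C^{1,\alpha}$. Thus the junctions of all orders are $C^{1,\alpha}$ submanifolds, and the phases outside $J$ are absent. By Brakke's theorem, the interfaces are smooth and move by mean curvature away from the junctions.

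In applications it suffices to know the flow at a single time.

\begin{theorem}\label{thm:slice}
Let $(\chi,\mu)$ be a weak flow.
\begin{itemize}
\item[a)] Let $(x_0,t_0)$ be an interior point of its domain. Suppose that for some $r_n\to0$ the slices at the times $t_0-r_n^2$, dilated by $r_n^{-1}$ about $x_0$, converge to $(\chi^\ell,\mu^\ell)$ for a simplex cone $\ell$, in $L^1_{loc}$ and as Radon measures respectively. Then $(x_0,t_0)$ is regular.
\item[b)] Let the flow be defined on $\R^d\times[0,T)$, with $\mu_0$ compactly supported. Suppose that $(\chi(\cdot,0),\mu_0)$ is described near every point by time-independent functions of class $C^1$. Then there is $T_0>0$ such that all points of $\R^d\times(0,T_0)$ are regular.
\end{itemize}
\end{theorem}

Together with \cite{ST}, part b) yields the short-time existence of classical solutions with junctions of all orders, in every dimension.

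In three dimensions we obtain Plateau's laws for the flow, wherever its Gaussian density $\Theta$ is less than two.

\begin{theorem}\label{thm:plateau}
Let $d=3$. Suppose that for almost every $t$, $\mu_t$-almost every point of multiplicity one lies on an interface $I_{i,j}$. Then the singular points in the open set $\{\Theta<2\}$ form a relatively closed set of parabolic Hausdorff dimension at most one.

In particular, outside a set of times of Hausdorff dimension at most $\frac12$, this part of the flow consists of smooth surfaces which meet in threes at $120^\circ$ along $C^{1,\alpha}$ curves, and these curves meet in fours at isolated points at the angle $\arccos(-\frac13)$.
\end{theorem}

We do not treat unequal surface tensions, and we make no claim about higher regularity at the junctions. We conclude this section by relating our solution concept to the phase-field model of \cite{FM}.

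\begin{remark}\label{rem:AC}
Let $u_\eps$ solve $\partial_tu_\eps=\Delta u_\eps-\eps^{-2}\partial_uW(u_\eps)$ with all surface tensions equal to one, under the hypotheses of \cite{LauxSimon}, which include convergence of the time-integrated energies. The analysis in \cite{LauxSimon} gives (A1), (A3) and (A4) for the limit. It also shows that the energy density $w_\eps$ and the tensor $T_\eps:=\eps\nabla u_\eps^{\mathsf T}\nabla u_\eps$ converge to $\mu_t\,dt$ and $\n\otimes\n\,\mu_t\,dt$. Hence $j_\eps:=-\eps\nabla u_\eps^{\mathsf T}\partial_tu_\eps=\Div(w_\eps\operatorname{Id}-T_\eps)$ converges to $H\mu_t\,dt$. We may then pass to the limit in
\[
\ddt\int\varphi w_\eps\,dx=\int w_\eps\partial_t\varphi-\eps\varphi|\partial_tu_\eps|^2+j_\eps\cdot\nabla\varphi\,dx,
\]
using $\eps|\partial_tu_\eps|^2\geq2j_\eps\cdot Y-Y\cdot T_\eps Y$ for arbitrary smooth vector fields $Y$. This gives (A2) for the right-continuous representative of $\mu_t$. Our results therefore apply to these limits, before and after topology changes.
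\end{remark}

\section{Strategy of the proof}

For $X_0=(x_0,t_0)$ and $s:=t_0-t>0$, let
\[
\rho_{X_0}(x,t):=(4\pi s)^{-\frac{d-1}2}e^{-\frac{|x-x_0|^2}{4s}},\qquad\rho:=\rho_{(0,0)} .
\]
For a cone of order $m$ with $0\in S$, the number $\Theta_m:=\int\rho\,d\mu^\ell$ is independent of $t$. For almost every $t$ we write $\mu_t=\sigma\Ha\llcorner\Gamma_t$ and denote the tangential divergence by $\Div_\Gamma$. The vector $H$ is normal to $\Gamma_t$ by \cite{Brakke}. The proof of Theorem~\ref{thm:main} relies on three further known results.
\begin{itemize}
\item[(B1)] \emph{Monotonicity} \cite{Huisken,Ecker}. For $0\leq\psi\in C^2_c$ and $V:=H+\frac{(x-x_0)^\perp}{2s}$,
\[
\ddt\int\psi\rho_{X_0}\,d\mu_t\leq-\int\psi\rho_{X_0}|V|^2\,d\mu_t-\int\rho_{X_0}\Div_\Gamma\nabla\psi\,d\mu_t .
\]
Consequently the density $\Theta(X_0):=\lim_{t\uparrow t_0}\int\psi\rho_{X_0}\,d\mu_t$, with $\psi=1$ near $x_0$, exists. It is upper semicontinuous and at least one on the support of the flow. The ratios $r^{1-d}\mu_t(B_r(x))$ are locally bounded.
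\item[(B2)] \emph{Brakke's regularity theorem} \cite{Brakke,KasaiTonegawa,Tonegawa}. Let integral Brakke flows with uniformly bounded mass in an open cylinder converge at each time to a fixed hyperplane with multiplicity one. Then on compact subsets they are eventually smooth graphs of multiplicity one moving by mean curvature, and the graphs converge smoothly. If the limit is zero, the flows eventually vanish on compact subsets.
\item[(B3)] \emph{The Gaussian multi-bubble theorem} \cite[Theorem~1.1]{MilmanNeeman}. Let $1\leq m\leq d$. If $\R^d$ is partitioned into $m+1$ sets of equal measure with respect to $\rho_{X_0}(\cdot,t)\,dx$, then the integral of $\rho_{X_0}(\cdot,t)$ over the union of their reduced boundaries is at least $\Theta_m$.
\end{itemize}

Let $\n$ be a unit normal of $\Gamma_t$ which equals $\n_{i,j}$ on $I_{i,j}$ for $i<j$. Set $\xi:=\xi_{i,j}/\sigma$ on $I_{i,j}$ and $\xi:=0$ elsewhere. Then $|\xi|\leq1$, and with $a_\chi:=\sum_i\chi_ia_i$ we have
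\begin{equation}\label{eq:e}
e_t=\mu_t-\Div a_\chi=(1-\xi\cdot\n)\mu_t,\qquad|\n-\xi|^2\mu_t\leq2e_t .
\end{equation}
In particular, if the excess tends to zero along a sequence, then $\chi\to\chi^\ell$ in $L^1$ and $\mu_t\to\mu^\ell$ at each time. The link between the relative energy and (B1) is the following identity.

\begin{lemma}\label{lem:radial}
If $0\in S$ and $\varphi=\varphi(|x|)$ is smooth with compact support, then
\begin{equation}\label{eq:radial}
\int\varphi\,d(\mu_t-\mu^\ell)=\int\varphi\,de_t+\int\frac{\varphi'(|x|)}{|x|}\,\vartheta_\chi\,dx .
\end{equation}
\end{lemma}
\begin{proof}
We have $\mu^\ell=\Div\nabla M$. By \eqref{eq:e}, the left-hand side equals $\int\varphi\,de_t-\int(a_\chi-\nabla M)\cdot\nabla\varphi\,dx$. Since the $\ell_i$ are linear, $(a_\chi-\nabla M)\cdot x=-\vartheta_\chi$.
\end{proof}

The excess also controls the distance of the interfaces from the faces, and it determines the cone. To state this, we define
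\[
h_t:=\sum_{i<j}(\vartheta_i^2+\vartheta_j^2)\,\Ha\llcorner I_{i,j},\qquad\|\ell-\ell'\|_{B_r(x)}:=r^{-1}\max_i\sup_{B_r(x)}|\ell_i-\ell_i'| .
\]

\begin{proposition}[Coercivity]\label{prop:coer}
a) If $0\in S$ and $\varphi\geq0$ is Lipschitz with compact support, then
\begin{equation}\label{eq:height}
\int\varphi\,dh_t\leq C\int(\varphi+|x||\nabla\varphi|)\vartheta_\chi\,dx+C\int\varphi|x|^2\,de_t .
\end{equation}

b) Let $\ell,\ell'$ be simplex cones with the same $J$ and let $B$ be a ball. If $\|\ell-\ell'\|_B\leq1$, then
\begin{equation}\label{eq:triangle}
\E_t(B|\ell')\leq C\E_t(B|\ell)+C\|\ell-\ell'\|_B^2 .
\end{equation}
If both spines meet the closed concentric ball of half the radius, then
\begin{equation}\label{eq:close}
\|\ell-\ell'\|_B^2\leq C\E_t(B|\ell)+C\E_t(B|\ell').
\end{equation}
\end{proposition}

From now on, $\psi$ is the square of a smooth radial cutoff which equals one on $B_{1/2}$ and is supported in $B_{3/4}$. For $s>0$ we define the Gaussian excess
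\[
G(s):=\int\psi\rho\,\big(de_t+s^{-1}\vartheta_\chi\,dx\big)\Big|_{t=-s}.
\]
It controls the excess at all later times.

\begin{proposition}[Relative energy inequality]\label{prop:forward}
Let $0\in S$ and $0<s\leq\frac14$. Consider a weak flow on $B_1\times[-s,0)$ with $\E_t(B_1|\ell)\leq\bar\E$ at all times. Then for $-s\leq t<0$,
\begin{equation}\label{eq:forward}
s^{-\frac{d-1}2}\int\psi\,e^{-\frac{|x|^2}{s-3t}}\big(de_t+s^{-1}\vartheta_\chi\,dx\big)\leq CG(s)+Ce^{-c/s}\bar\E .
\end{equation}
In particular, $\E(Q_{\sqrt s}|\ell)\leq CG(s)+Ce^{-c/s}\bar\E$.
\end{proposition}

Combining this with \eqref{eq:radial} and (B1), we obtain our key estimate. It needs no smallness assumption.

\begin{proposition}[Non-concentration]\label{prop:log}
Consider a weak flow in $Q_1$ and a cone $\ell$ of order $m$ with $0\in S$. If $\Theta(0,0)\geq\Theta_m$, then
\[
\E(Q_r|\ell)\leq C\log(e/r)\,\E(Q_1|\ell)\qquad\text{for all }0<r\leq1 .
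\]
\end{proposition}

Theorem~\ref{thm:main} is proved by induction on the order. In the remaining three propositions, $m\geq2$ and the theorem is assumed for all smaller orders.

\begin{proposition}[Regularity away from the spine]\label{prop:off}
Theorem~\ref{thm:main} holds for order $m$ if $Q^\theta$ is replaced by $Q^\theta\cap\{\dist(x,S)>\theta\}$.
\end{proposition}

\begin{proposition}[Points of high density]\label{prop:holes}
In the setting of Theorem~\ref{thm:main} for order $m$, let $\eps_0$ be small. Then for each $(y,t)\in Q^\theta$ with $y\in S$ there is $b\in S^\perp$ with $|b|\leq C\eps$ and $\Theta(y+b,t)\geq\Theta_m$.
\end{proposition}

\begin{proposition}[Excess decay]\label{prop:decay}
There are $\alpha,\eps_1>0$ and $k\in\mathbb N$ with the following property. Consider a weak flow in $Q_{2^k}$ with $\Theta(0,0)\geq\Theta_m$. Let $A(r)$ be the minimum of $\E(Q_r|\ell)$ over all cones of order $m$ with a given $J$ and with $0\in S$. If $\eps\leq\eps_1$ and $A(2^j)\leq4^{\alpha j}\eps^2$ for $j=1,\ldots,k$, then $A(1)\leq\eps^2$.
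\end{proposition}

\section{The relative energy argument}

\subsection{Proof of the coercivity estimates}

\begin{proof}[Proof of Proposition~\ref{prop:coer}]
\emph{Proof of \eqref{eq:height}:} We apply the divergence theorem on $E_i$ to $-\varphi\vartheta_i^2a_i$ and sum over $i$. Since $\vartheta_i\leq C|x|$, this gives
\[
\sum_{i<j}\int_{I_{i,j}}\varphi\,(\vartheta_j^2a_j-\vartheta_i^2a_i)\cdot\n_{i,j}\,d\Ha\leq C\int(\varphi+|x||\nabla\varphi|)\vartheta_\chi\,dx .
\]
It remains to check that
\[
(\vartheta_j^2a_j-\vartheta_i^2a_i)\cdot\n_{i,j}\geq(\vartheta_i^2+\vartheta_j^2)\big(\tfrac14-C(1-\xi_{i,j}\cdot\n_{i,j})\big).
\]
If $i,j\in J$, then $a_j\cdot\xi_{i,j}=-a_i\cdot\xi_{i,j}=\frac12$, and we use $\frac12-|\n_{i,j}-\xi_{i,j}|\geq\frac14-|\n_{i,j}-\xi_{i,j}|^2$. Otherwise $|\xi_{i,j}|^2\leq\frac m{2(m+1)}<\frac12$. Then $1-\xi_{i,j}\cdot\n_{i,j}\geq\frac14$, and the inequality holds for large $C$.

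\emph{Proof of \eqref{eq:triangle}:} Let $B=B_1$ and $\kappa:=\|\ell-\ell'\|_B$. By \eqref{eq:e} we have $\mu_t(B_1)\leq e_t(B_1)+C$. Since $|\xi'|=|\xi|$, the identity $2(1-\xi\cdot\n)=|\n-\xi|^2+1-|\xi|^2$ gives $e'_t\leq2e_t+C\kappa^2\mu_t$.

For the bulk error we use $|\vartheta_i'-\vartheta_i|\leq2\kappa$. Where $\vartheta_\chi\geq\kappa$, it gives $\vartheta'_\chi\leq3\vartheta_\chi$. Where $\vartheta_\chi<\kappa$, we have $\vartheta'_\chi\leq3\kappa$, and $\vartheta'_\chi$ vanishes unless two of the $\vartheta_i$ are at most $2\kappa$. This happens only within distance $C\kappa$ of the faces, hence on a set of volume at most $C\kappa$.

\emph{Proof of \eqref{eq:close}:} Again let $B=B_1$. The cones in question form a compact family, and $\int_{B_1}\min_i(\vartheta_i+\vartheta_i')\,dx$ vanishes only if $\ell=\ell'$. We may therefore assume that $\kappa$ is small.

Each face $F_{i,j}$ contains a disc $D\subset B_{3/4}$ of fixed radius, on a fixed neighborhood of which all other $\vartheta_k$ are at least $c$. Put $u:=\ell_j-\ell_i$ and $u':=\ell_j'-\ell_i'$. In this neighborhood, $\vartheta_\chi+\vartheta'_\chi\geq\min\{|u|,|u'|\}$ wherever $uu'<0$. Integrating along the normals of $D$, we find
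\[
\int_{B_1}\vartheta_\chi+\vartheta_\chi'\,dx\geq c\int_D|u'|^2\,d\Ha\geq c\sup_{B_1}|u-u'|^2 .
\]
The last step holds because $u=0$ on $D$ and $\nabla u,\nabla u'$ are nearby unit vectors. Since the $\ell_i$ and the $\ell_i'$ sum to zero, \eqref{eq:close} follows.
\end{proof}

\subsection{Evolution of the localized relative energy}

By \eqref{eq:e} we have $\int\varphi\,de_t=\int\varphi\,d\mu_t+\int a_\chi\cdot\nabla\varphi\,dx$. For smooth $\varphi\geq0$ with compact support, (A2) and (A4) thus give
\[
\ddt\int\varphi\,de_t\leq\int\partial_t\varphi\,de_t-\int\varphi|H|^2\,d\mu_t+\int(H\cdot\n)(\n-\xi)\cdot\nabla\varphi\,d\mu_t .
\]
By Young's inequality and \eqref{eq:e},
\begin{equation}\label{eq:dte}
\ddt\int\varphi\,de_t+\frac14\int\varphi|H|^2\,d\mu_t\leq\int\partial_t\varphi+\frac23\frac{|\nabla\varphi|^2}\varphi\,de_t .
\end{equation}
For the bulk error, (A4) yields
\begin{equation}\label{eq:dtbulk}
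\ddt\int\varphi\vartheta_\chi\,dx=\int\partial_t\varphi\,\vartheta_\chi\,dx+\sum_{i<j}\int_{I_{i,j}}\varphi(\vartheta_i-\vartheta_j)H\cdot\n_{i,j}\,d\Ha .
\end{equation}
The nonsmooth part $M$ of $\vartheta_i$ causes no difficulty here, as it is common to all phases.

\begin{proof}[Proof of Proposition~\ref{prop:forward}]
Let $\lambda:=s-3t\in[s,4s]$ and $\varphi:=\psi s^{-(d-1)/2}e^{-|x|^2/\lambda}$. Up to terms of size $Ce^{-c/s}$ which involve $\nabla\psi$,
\[
\partial_t\varphi=-\frac{3|x|^2}{\lambda^2}\varphi,\qquad\partial_t\varphi+\frac23\frac{|\nabla\varphi|^2}\varphi=-\frac{|x|^2}{3\lambda^2}\varphi .
\]
For $\kappa\in(0,1)$ we set $Y:=\int\varphi\,(de_t+\kappa s^{-1}\vartheta_\chi\,dx)$. We add $\kappa/s$ times \eqref{eq:dtbulk} to \eqref{eq:dte} and absorb $H$ by Young's inequality. This gives
\[
\ddt Y\leq-c\int\frac{|x|^2}{s^2}\varphi\Big(de_t+\frac\kappa s\vartheta_\chi\,dx\Big)+\frac{2\kappa^2}{s^2}\int\varphi\,dh_t+Ce^{-c/s}\bar\E .
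\]
By \eqref{eq:height}, the second term on the right is at most
\[
\frac Cs Y+C\kappa^2\int\frac{|x|^2}{s^2}\varphi\Big(de_t+\frac1s\vartheta_\chi\,dx\Big)+Ce^{-c/s}\bar\E .
\]
For small $\kappa=\kappa(d)$ we obtain $\ddt Y\leq CY/s+Ce^{-c/s}\bar\E$. Gronwall's inequality on $[-s,t]$ proves \eqref{eq:forward}, because $Y(-s)\leq CG(s)$.
\end{proof}

\subsection{The estimate at points of high density}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
We write $\bar\E:=\E(Q_1|\ell)$ and $s=-t\in(0,\frac14]$, and we define
\[
W(s):=\int\psi\rho\,d(\mu_t-\mu^\ell),\qquad\beta(s):=\frac1s\int\psi\rho\,\vartheta_\chi\,dx .
\]
Lemma~\ref{lem:radial} shows that
\begin{equation}\label{eq:weiss}
W(s)=\int\psi\rho\,de_t-\tfrac12\beta(s)+O(e^{-c/s}\bar\E).
\end{equation}

\emph{Step 1: Monotonicity with an error of the size of the excess.} Since $\psi$ is radial,
\[
\Div_\Gamma\nabla\psi=q_1(|x|)+q_2(|x|)(x\cdot\n)^2
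\]
with smooth functions $q_1,q_2$ supported in $[\frac12,\frac34]$. The static cone satisfies (B1) with equality, and with $V=0$ and $x\cdot\n=0$. We subtract this equality from (B1).

The term $\int\rho q_1\,d(\mu_t-\mu^\ell)$ is $O(e^{-c/s}\bar\E)$ by \eqref{eq:radial}. As $x\cdot\xi_{i,j}=\vartheta_i-\vartheta_j$, we have $(x\cdot\n)^2\mu_t\leq4h_t+4e_t$ in $B_1$. By \eqref{eq:height}, the term with $q_2$ is therefore of the same order. Hence
\[
\ddt W\leq-\int\psi\rho|V|^2\,d\mu_t+Ce^{-c/s}\bar\E .
\]
We have $W(\frac14)\leq C\bar\E$ by \eqref{eq:weiss}, and $W(s)\to\Theta(0,0)-\Theta_m\geq0$ as $s\to0$. It follows that $W\leq C\bar\E$ and, using \eqref{eq:weiss} again,
\begin{equation}\label{eq:VG}
\int_{-1/4}^0\int\psi\rho|V|^2\,d\mu_t\,dt\leq C\bar\E,\qquad G(s)\leq C\bar\E+\tfrac32\beta(s).
\end{equation}

\emph{Step 2: Growth of the bulk error.} The function $g_i:=s^{-1}\rho\vartheta_i$ is $s^{-d/2}$ times a function of $x/\sqrt s$. Hence $\partial_tg_i=\Div(xg_i)/(2s)$. We insert this into \eqref{eq:dtbulk} and integrate by parts on each $E_i$, which gives
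\begin{equation}\label{eq:dtbeta}
\ddt\beta=\frac1s\sum_{i<j}\int_{I_{i,j}}\psi\rho(\vartheta_i-\vartheta_j)V\cdot\n_{i,j}\,d\Ha+O(e^{-c/s}\bar\E).
\end{equation}
Let $s\leq\frac18$. We use \eqref{eq:height}, and then \eqref{eq:forward} with $2s$ in place of $s$. At time $-s$ the weight in the latter is $e^{-|x|^2/(5s)}$, so
\[
\frac1s\int\psi\rho\,dh_t\leq C\int\psi\rho\Big(1+\frac{|x|^2}s\Big)\Big(de_t+\frac1s\vartheta_\chi\,dx\Big)+C\bar\E\leq CG(2s)+C\bar\E .
\]
By \eqref{eq:VG}, this is at most $C\beta^*(s)$, where $\beta^*(s):=\bar\E+\sup_{[s,1/4]}\beta$. Note that $\beta^*(\frac18)\leq C\bar\E$. Integrating \eqref{eq:dtbeta} and applying the Cauchy-Schwarz inequality with \eqref{eq:VG}, we get
\[
\beta^*(s)\leq C\bar\E+C\big(\bar\E\,\beta^*(s)\log(1/s)\big)^{1/2}.
\]
Thus $G(s)\leq C\beta^*(s)\leq C\bar\E\log(1/s)$. Proposition~\ref{prop:forward} concludes the proof.
\end{proof}

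\section{Lower orders and construction of points of high density}

\subsection{Cones of order one}\label{sec:one}

Let $m=1$ and $J=\{1,2\}$. If $\eps_0$ is small, then by \eqref{eq:e} and (B2) the flow is a smooth graph $\{\xi_{1,2}\cdot x=u\}$ of multiplicity one in $Q^{\theta/2}$. The function $u$ is small in $C^3$ and solves
\begin{equation}\label{eq:graph}
\partial_tu=\Delta u-\frac{\nabla u\cdot\nabla^2u\,\nabla u}{1+|\nabla u|^2}.
\end{equation}
By (A1) and (A3), $\chi$ is constant on either side of the graph. By the smallness of the bulk error, these constants are the phases of the cone. Hence $\int u^2\,d\Ha\leq2\eps^2$ at each time. Interior estimates for \eqref{eq:graph}, viewed as a linear equation, bound $u$ and its derivatives by $C\eps$. The choice $f_1:=\ell_1+u$, $f_2:=\ell_2$ proves Theorem~\ref{thm:main} for $m=1$.

\subsection{Regularity away from the spine}

Local descriptions of a flow can be glued by taking convex combinations.

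\begin{lemma}\label{lem:glue}
Let $(f_i^k)_{i\in J}$ describe the flow on open sets $O_k$, and let $(\varphi_k)$ be a smooth, locally finite partition of unity subordinate to the $O_k$. If the components of $f:=\sum_k\varphi_kf^k$ have affinely independent gradients, then $f$ describes the flow.
\end{lemma}
\begin{proof}
By affine independence, a component $f_i^k$ is largest at $(x,t)$ if and only if $x$ lies in the support of $\chi_i(\cdot,t)$. The set of largest components is therefore the same for all $k$, and hence also for $f$. So $f$ defines the same phases and interfaces, and these determine the normals.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:off}]
By compactness and Lemma~\ref{lem:glue}, it suffices to construct $f$ in a fixed neighborhood of a given point $(x,t)\in Q_1$ with $x\notin S$. The set $J':=\{i:\vartheta_i(x)=0\}$ is a proper subset of $J$. We choose $r>0$ so small that $Q':=Q_r(x,t+\frac12r^2)$ is compactly contained in $Q_1$ and that $\vartheta_k\geq c>0$ on $B_r(x)$ for all $k\notin J'$.

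If $J'=\{i\}$, then for small $\eps_0$ the measures $\mu_t$ vanish near $(x,t)$ by (B2). Only phase $i$ is present there, and we take $f=\ell$.

Otherwise let $\bar\ell$ be the average of the $\ell_i$ over $J'$. The functions $\ell_i':=\ell_i-\bar\ell$, $i\in J'$, define a simplex cone of smaller order whose spine contains $x$. On $B_r(x)$ we have $\vartheta_i'=\vartheta_i$ for $i\in J'$ and $\vartheta_k'\leq C\vartheta_k$ for $k\notin J'$. Moreover $e'_t\leq e_t+Ch_t$ there, because $\xi'_{i,j}=\xi_{i,j}$ unless one of the indices lies outside $J'$. By \eqref{eq:height} we conclude that $\E(Q'|\ell')\leq C\eps^2$.

The induction hypothesis now provides functions $f_i'$, $i\in J'$. We set $f_i:=f_i'+\bar\ell$ for $i\in J'$ and $f_k:=\ell_k$ for $k\in J\setminus J'$. For small $\eps_0$ the latter components are nowhere largest, so $f$ describes the flow.
\end{proof}

\subsection{Points of high density}

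\begin{proof}[Proof of Proposition~\ref{prop:holes}]
Let $(y,t_0)$ be the given point. We set $B:=B_{\theta/2}(y)$ and $D:=\{y+b:b\in S^\perp,\ |b|\leq\delta\}$, with a small $\delta=\delta(d,\theta)$ to be fixed in Step 2.

\emph{Step 1: Existence.} Fix $i_0\in J$. At time $t_0-s$ we partition $\R^d$ into the sets $\tilde E_i:=E_i\cap B$, $i\in J\setminus\{i_0\}$, and the remainder $\tilde E_{i_0}$. Let $p_i(x)$ be the measure of $\tilde E_i$ for the probability density proportional to $\rho_{(x,t_0)}(\cdot,t_0-s)$. The continuous map $\Pi:=\sum_{i\in J}p_ia_i$ from $D$ to $S^\perp$ satisfies
\[
\Pi(x)\cdot(x-y)=M(x)-\sum_{i\in J}p_i(x)\vartheta_i(x).
\]
On the boundary sphere of $D$ we have $M\geq c\delta$. By Proposition~\ref{prop:off}, near this sphere only phases in $J$ occur, and $\vartheta_\chi\leq C_\delta\eps$ pointwise. For small $\eps$ and all sufficiently small $s$, the map $\Pi$ thus points outwards on the sphere. By Brouwer's theorem it has a zero $x_s\in D$.

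At $x_s$ all $p_i$ are equal. The contribution of $\partial B$ to the Gaussian area is exponentially small, so (B3) and (A3) give
\[
\int_B\rho_{(x_s,t_0)}\,d\mu_{t_0-s}\geq\Theta_m-o(1)\qquad\text{as }s\to0 .
\]
Let $\tilde\psi$ be a cutoff in $B_1$ with $\tilde\psi=1$ on $B$. By (B1), for small $s'>s$,
\[
\int\tilde\psi\rho_{(x_s,t_0)}\,d\mu_{t_0-s'}\geq\Theta_m-o(1)-Ce^{-c/s'}.
\]
We let $s\to0$ along a sequence for which $x_s$ converges to some $y+b\in D$, and then let $s'\to0$. This shows $\Theta(X)\geq\Theta_m$ at $X:=(y+b,t_0)$.

\emph{Step 2: The bound on $b$.} Let $\ell^b:=\ell(\cdot-b)$. By \eqref{eq:triangle} and Proposition~\ref{prop:log}, we have for $r\leq\theta/4$
\begin{equation}\label{eq:logb}
\E(Q_r(X)|\ell^b)\leq C(\eps^2+|b|^2)\log(e/r).
\end{equation}
Trivially, $\E(Q_r(X)|\ell)\leq r^{-d-1}\eps^2$. If $|b|\leq r/2$, then \eqref{eq:close} yields
\[
r^{-2}|b|^2\leq C_1(\eps^2+|b|^2)\log(e/r)+C_1r^{-d-1}\eps^2,
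\]
where $C_1=C_1(d,\theta)$. We fix $r$ with $C_1r^2\log(e/r)\leq\frac12$ and take $\delta:=r/2$. Then $|b|\leq C\eps$.
\end{proof}

\section{The linearized problem}

Let $\ell$ be a cone of order $m\geq2$ with $0\in S$. Let $Z$ be the set where at least four cells meet, which is empty for $m=2$. Along $F_{i,j,k}$ we denote the inner conormal of $F_{i,j}$ by $\nu_{i,j}$. The vectors $\nu_{i,j},\nu_{j,k},\nu_{k,i}$ arise from $\xi_{i,j},\xi_{j,k},\xi_{k,i}$ by a common rotation through $90^\circ$, and they sum to zero. For functions on a face, $\nabla$ and $\Delta$ are tangential.

The linearization of \eqref{eq:MCF} is a system for functions $v_{i,j}=-v_{j,i}$:
\begin{equation}\label{eq:lin}
\begin{aligned}
&\partial_tv_{i,j}=\Delta v_{i,j}&&\text{in }F_{i,j},\\
&v_{i,j}+v_{j,k}+v_{k,i}=0,\quad\partial_\nu v_{i,j}=\partial_\nu v_{j,k}=\partial_\nu v_{k,i}&&\text{on }F_{i,j,k}\setminus Z .
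\end{aligned}
\end{equation}
Each skew-symmetric matrix $K$ gives the solution $v^K_{i,j}:=K\xi_{i,j}\cdot x$, an infinitesimal rotation of the cone. We write $\int_F$ for the sum of the integrals over all faces.

\begin{proposition}\label{prop:liouville}
There is $\gamma=\gamma(d)>0$ with the following property. Let $v$ solve \eqref{eq:lin} for $t<0$ and be smooth up to the boundary of the faces, except on $Z$. Assume that
\[
|\nabla v|^2\leq C\log\big(e+\dist(x,Z)^{-1}\big)
\]
on each compact subset of $\R^d\times(-\infty,0)$, and that for some $\alpha\in(0,\gamma)$
\begin{equation}\label{eq:growth}
\int_{F\cap B_R}|\nabla v(\cdot,t)|^2\leq CR^{d-1+2\alpha}\qquad\text{for }R\geq1,\ -R^2<t<0 .
\end{equation}
Then $v_{i,j}=v^K_{i,j}+c_{i,j}$ for a skew-symmetric $K$ and constants $c_{i,j}$.
\end{proposition}

\begin{proof}
\emph{Step 1: A Bochner inequality.} Let $U:=|\nabla v|^2$, so that $(\partial_t-\Delta)U=-2|\nabla^2v|^2$. On each face $(\partial_t+\Delta)\rho=0$, and $\partial_\nu\rho=0$ on its boundary. At $F_{i,j,k}$, let $q$ be the common value of the conormal derivatives, let $\bar v:=v_{i,j}+v_{j,k}+v_{k,i}$, and let $y$ denote the variables along the junction. Summing over the three faces and using $\bar v=0$, we find
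\[
\sum\partial_\nu U=2\nabla_yq\cdot\nabla_y\bar v+2q(\partial_t-\Delta_y)\bar v=0 .
\]
Hence for every Lipschitz function $\eta(x)$ with compact support in $\R^d\setminus Z$, all boundary terms cancel, and
\begin{align*}
\ddt\int_F\eta^2U\rho&=-2\int_F\eta^2|\nabla^2v|^2\rho-\int_F\rho\nabla U\cdot\nabla\eta^2+\int_FU\nabla\eta^2\cdot\nabla\rho\\
&\leq-\int_F\eta^2|\nabla^2v|^2\rho+4\int_FU|\nabla\eta|^2\rho+2\int_FU|\eta||\nabla\eta||\nabla\rho| .
\end{align*}

To remove the cutoff near $Z$, put $\tau:=\log\log(1/\dist(x,Z))$ near $Z$. For large $L$ let $\eta_L$ be zero where $\tau\geq2L$, affine in $\tau$ where $L\leq\tau\leq2L$, and one elsewhere. In a fixed ball, the part of the faces within distance $2^{-j}$ of $Z$ has measure at most $C4^{-j}$. Summing over dyadic distances, we get on compact time intervals
\[
\int_{F\cap B_{2R}}U|\nabla\eta_L|^2\leq\frac{C_R}{L^2}\sum_{ce^L\leq j\leq Ce^{2L}}\frac1j\leq\frac{C_R}L .
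\]
We take $\eta$ to be $\eta_L$ times a cutoff for $B_R$ in $B_{2R}$. We let $L\to\infty$ and then, using \eqref{eq:growth}, $R\to\infty$. The same argument applies to $v-v^K$, so for every skew-symmetric $K$
\begin{equation}\label{eq:bochner}
\ddt\int_F|\nabla(v-v^K)|^2\rho\leq-\int_F|\nabla^2v|^2\rho .
\end{equation}

\emph{Step 2: Rigidity.} We claim that
\begin{equation}\label{eq:korn}
g(t):=\min_K\int_F|\nabla(v-v^K)|^2\rho\leq C_0|t|\int_F|\nabla^2v|^2\rho
\end{equation}
with $C_0=C_0(d)$. By scaling, let $t=-1$. Denote the last integral by $P^2$.

The faces are convex, so the Gaussian Poincar\'e inequality provides constant vectors $z_{i,j}=-z_{j,i}\in\xi_{i,j}^\perp$ with $\int_F|\nabla v-z|^2\rho\leq CP^2$. The junction conditions imply that $\nabla v_{i,j}+\nabla v_{j,k}+\nabla v_{k,i}=0$ on $F_{i,j,k}\setminus Z$. By the trace inequality, $|z_{i,j}+z_{j,k}+z_{k,i}|\leq CP$. As this is a finite-dimensional linear condition, we may change the $z_{i,j}\in\xi_{i,j}^\perp$ by at most $CP$ so that all these sums vanish.

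Then $z_{i,j}=z_j-z_i$ for vectors $z_i$ with $\sum_{i\in J}z_i=0$. Define a linear map on $S^\perp$ by $Ka_i:=z_i$. It satisfies $\xi_{i,j}\cdot K\xi_{i,j}=0$ for all $i,j\in J$. The matrices $\xi_{i,j}\otimes\xi_{i,j}$ span the symmetric matrices on $S^\perp$, so $x\cdot Kx=0$ on $S^\perp$. Thus $K$ extends to a skew-symmetric matrix on $\R^d$ with $z_{i,j}=K\xi_{i,j}$. This proves \eqref{eq:korn}.

\emph{Step 3: Conclusion.} Let $\gamma:=1/C_0$. By \eqref{eq:bochner} and \eqref{eq:korn}, the function $|t|^{-\gamma}g(t)$ is nonincreasing. By \eqref{eq:growth}, $g(t)\leq C|t|^\alpha$ for $t\leq-1$. Letting $t\to-\infty$ shows that $g\equiv0$. At each time $v$ therefore has the asserted form, and $\partial_tv=\Delta v=0$.
\end{proof}

\section{Excess decay and proof of the main results}

\subsection{Decay of the excess}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
We fix $\alpha\in(0,\gamma)$, not larger than the H\"older exponent for the smaller orders. Suppose that the statement fails for every $k=n$ and $\eps_1=4^{-n}$. We obtain flows $(\chi^n,\mu^n)$ and numbers $0<\eps_n\leq4^{-n}$ which satisfy the hypotheses, while $A(1)>\eps_n^2$.

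By \eqref{eq:close}, the optimal cones at the scales $2^j$ and $2^{j+1}$ differ by at most $C2^{\alpha j}\eps_n$. After rotating and relabeling, the optimal cone at scale $2$ is a fixed cone $\ell$. Summing over $j$ and using \eqref{eq:triangle}, we get
\begin{equation}\label{eq:large}
\E(Q_R|\ell)\leq CR^{2\alpha}\eps_n^2\qquad\text{for }1\leq R\leq2^n .
\end{equation}
In Steps 1 to 3 we work on an arbitrary compact subset of $\R^d\times(-\infty,0)$, on which the constants may depend.

\emph{Step 1: The limit away from the spine.} By Proposition~\ref{prop:off}, the flows are described away from $S$ by functions $f^n$ for which $(f^n-\ell)/\eps_n$ is bounded in $C^{1,\alpha}$. Along a subsequence, these quotients and their gradients converge locally uniformly, say to $g$ and $\nabla g$. We set $v_{i,j}:=g_j-g_i$ on $F_{i,j}\setminus S$. The interface $I_{i,j}$ lies within distance $C\eps_n$ of $F_{i,j}$, and on it
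\begin{equation}\label{eq:expand}
\xi_{i,j}\cdot x=-\eps_nv_{i,j}+o(\eps_n),\qquad\n_{i,j}=\xi_{i,j}+\eps_n\nabla v_{i,j}+o(\eps_n).
\end{equation}
In particular $v$ does not depend on the choice of the $f^n$, and a diagonal argument defines it for all $t<0$. By \eqref{eq:graph}, it solves the heat equation in the interior of the faces.

\emph{Step 2: No concentration at the spine.} Let $y\in S$ and $t<0$, and let $r$ be small. Proposition~\ref{prop:holes} and \eqref{eq:logb} provide points $X_n=(y+b_n,t+r^2)$ with
\begin{equation}\label{eq:near}
|b_n|\leq C\eps_n,\qquad\E(Q_{4r}(X_n)|\ell^{b_n})\leq C\eps_n^2\log(e/r),
\end{equation}
where $C$ is independent of $r$. We apply Proposition~\ref{prop:off} in $Q_{4r}(X_n)$ and compare with \eqref{eq:expand}. For $x=y+x'\in F_{i,j}$ with $x'\in S^\perp$ and $|x'|=r$, this gives
\begin{equation}\label{eq:pointwise}
|\nabla v_{i,j}(x,t)|+r^{-1}\limsup_{n\to\infty}\big|v_{i,j}(x,t)+\xi_{i,j}\cdot b_n/\eps_n\big|\leq C\sqrt{\log(e/r)} .
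\end{equation}

The measure $e_t$ is unchanged when the cone is translated. Thus \eqref{eq:near} and \eqref{eq:triangle} imply, for large $n$,
\[
e^n_t(B_{2r}(y))+\int_{B_{2r}(y)}\vartheta_{\chi^n}\,dx\leq C\eps_n^2r^{d-1}\log(e/r).
\]
A bounded part of the $r$-neighborhood of $S$ is covered by $Cr^{m-d}$ such balls. Its total contribution is at most $C\eps_n^2r^{m-1}\log(e/r)$, which is negligible as $r\to0$ since $m\geq2$.

Outside this neighborhood we use \eqref{eq:expand}. There $e^n_t=\frac12|\n-\xi|^2\mu^n_t$. Moreover $\vartheta_{\chi^n}=O(\eps_n)$, and up to a set of volume $O(\eps_n^2)$ around the triple junctions, $\vartheta_{\chi^n}$ equals $|\xi_{i,j}\cdot x|$ between $F_{i,j}$ and $I_{i,j}$ and vanishes elsewhere. Altogether, for all $t<0$ and $R>0$,
\begin{equation}\label{eq:strong}
\frac{e_t^n(B_R)}{\eps_n^2}\to\frac12\int_{F\cap B_R}|\nabla v|^2,\qquad\frac1{\eps_n^2}\int_{B_R}\vartheta_{\chi^n}\,dx\to\frac12\int_{F\cap B_R}v^2 .
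\end{equation}

\emph{Step 3: The junction conditions.} Near a point of $F_{i,j,k}\setminus Z$ we identify each of the three faces with the half-space $\{(r,y):r\geq0\}$, by writing $x=y+r\nu_{i,j}$. We shall show that the sum $v_{i,j}+v_{j,k}+v_{k,i}$ satisfies the homogeneous Dirichlet condition at $r=0$, and that the differences of the three functions satisfy the homogeneous Neumann condition. By odd and even reflection, $v$ is then smooth up to the junction and solves \eqref{eq:lin}.

If $m\geq3$, then $S\subset Z$ and Step 1 applies at the junction. The Dirichlet condition follows from $v_{i,j}=g_j-g_i$. The angle condition and \eqref{eq:expand} give $\nabla v_{i,j}+\nabla v_{j,k}+\nabla v_{k,i}=0$. The component of this identity orthogonal to the junction says that the three conormal derivatives agree.

Now let $m=2$ and $J=\{1,2,3\}$, so that the junction is $S$. Sums are taken over the pairs $(1,2),(2,3),(3,1)$. Since $\sum\xi_{i,j}=0$, estimate \eqref{eq:pointwise} gives $|\sum v_{i,j}|\leq Cr\sqrt{\log(e/r)}$. This is the Dirichlet condition.

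For the Neumann condition, fix $p\in S^\perp$ and put $w:=\sum(p\cdot\xi_{i,j})v_{i,j}$. Every difference of two of the functions is of this form. Let $\zeta:=\varphi(y,t)\eta(|x'|/\delta)$, where $\varphi$ is a test function and $\eta$ is a smooth cutoff with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ on $[1,\infty)$. The first variation formula for the vector field $\zeta p$ reads
\[
\iint p\cdot\nabla\zeta-(p\cdot\n)(\n\cdot\nabla\zeta)\,d\mu^n_t\,dt=-\iint\zeta\,p\cdot H\,d\mu_t^n\,dt .
\]
The support of $\zeta$ has $\mu_t^n$-measure at most $C\delta+o(1)$, and $\iint|H|^2\,d\mu^n_t\,dt\leq C\eps_n^2$ on it by \eqref{eq:dte}. So the right-hand side is bounded by $C\eps_n(\sqrt\delta+o(1))$. Where $|x'|\leq\delta/2$, the vector $\nabla\zeta$ is orthogonal to $p$ and to $\xi$. The integrand on the left is at most $C|\n-\xi|$ there, and by \eqref{eq:e} this region obeys the same bound. Where $\delta/2<|x'|<\delta$, we use \eqref{eq:expand} to expand the integrand on $I_{i,j}$ as
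\[
(p\cdot\nu_{i,j})\partial_r\zeta-\eps_n(p\cdot\xi_{i,j})\nabla v_{i,j}\cdot\nabla\zeta+o(\eps_n).
\]
The area element is $1+O(\eps_n^2)$, and the leading terms cancel because $\sum\nu_{i,j}=0$. Dividing by $\eps_n$, we arrive at
\[
\Big|\iint_{\{\delta/2<r<\delta\}}\nabla w\cdot\nabla\zeta\Big|\leq C\sqrt\delta .
\]
Since $\nabla w\in L^2_{loc}$ up to $r=0$, it follows that $\iint\varphi\,\partial_rw\,\partial_r(\eta(r/\delta))\to0$ as $\delta\to0$.

Let $\Psi$ be a test function on the closed half-space which is independent of $r$ near $r=0$. Testing the heat equation for $w$ with $(1-\eta(r/\delta))\Psi$ and letting $\delta\to0$ gives $\iint\nabla w\cdot\nabla\Psi-w\partial_t\Psi=0$. By approximation this holds for all test functions on the closed half-space, which is the Neumann condition.

\emph{Step 4: Conclusion.} By \eqref{eq:large}, \eqref{eq:pointwise} and \eqref{eq:strong}, Proposition~\ref{prop:liouville} applies to $v$. Hence $v_{i,j}=v^K_{i,j}+c_{i,j}$. Proposition~\ref{prop:log} at the origin and \eqref{eq:strong} give $\int_{F\cap B_r}v^2\leq Cr^{d+1}\log(e/r)$, so all $c_{i,j}$ vanish.

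Let $\ell^n$ be the rotated cone with gradients $e^{\eps_nK}a_i$. By \eqref{eq:triangle}, the bound \eqref{eq:large} also holds for $\ell^n$. We repeat Steps 1 and 2 with $\ell^n$ in place of $\ell$, in rotated coordinates. The new limit is $v-v^K=0$. Hence \eqref{eq:strong} gives $\E_{-1}(B_R|\ell^n)=o(\eps_n^2)$ for each $R\geq2$. Proposition~\ref{prop:forward}, rescaled to $B_R$ and applied with $s=R^{-2}$, now yields
\[
\limsup_{n\to\infty}\eps_n^{-2}\E(Q_1|\ell^n)\leq Ce^{-cR^2}R^{2\alpha},
\]
with $C$ independent of $R$. For large $R$ this contradicts $A(1)>\eps_n^2$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $m=1$ was settled in Section~\ref{sec:one}. Let $m\geq2$ and assume the theorem for smaller orders. By Proposition~\ref{prop:off} and Lemma~\ref{lem:glue}, it suffices to construct $f$ in a neighborhood of a given point of $\overline{Q^\theta}\cap(S\times\R)$, whose size depends only on $d$ and $\theta$.

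\emph{Step 1: Tangent cones.} For $(y,t)\in Q^{\theta/2}$ with $y\in S$, choose a point $X(y,t)=(y+b(y,t),t)$ as in Proposition~\ref{prop:holes}. Let $\Sigma$ be the set of these points. For $X=(x,t)\in\Sigma$, the excess with respect to $\ell^b$ in a cylinder of fixed size is at most $C\eps^2$. By induction over dyadic scales, Proposition~\ref{prop:decay} gives $A(r)\leq C\eps^2r^{2\alpha}$ at $X$. By \eqref{eq:close} the optimal cones converge geometrically, and by \eqref{eq:triangle} their limit $\ell^X$ satisfies
\begin{equation}\label{eq:tangent}
\ell^X(x)=0,\qquad\|\ell^X-\ell\|_{B_1}\leq C\eps,\qquad\E(Q_r(X)|\ell^X)\leq C\eps^2r^{2\alpha}\quad\text{for }r\leq c .
\end{equation}

Let $X,X'\in\Sigma$ with $|X-X'|\leq r\leq c$. We apply \eqref{eq:close} in $B_{4r}(x)$ at the time $\min\{t,t'\}-r^2$ and obtain
\begin{equation}\label{eq:jets}
\sup_{B_{4r}(x)}|\ell^X-\ell^{X'}|\leq C\eps r^{1+\alpha}.
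\end{equation}
Evaluating at $x'$ and using \eqref{eq:tangent}, we find $|b-b'|\leq C\eps|X-X'|$. For small $\eps$, the function $b$ is therefore Lipschitz with constant $C\eps$ for the parabolic distance.

\emph{Step 2: Construction of $f$.} We follow Whitney's extension procedure \cite{Whitney}. For $Y=(y+x',t)$ with $x'\in S^\perp$, let $r(Y):=|x'-b(y,t)|$. This function is Lipschitz and comparable to the parabolic distance from $\Sigma$. We cover the complement of $\Sigma$ in our neighborhood, with bounded overlap, by parabolic balls $O_k$ with centers $Y_k=(y_k+x_k',t_k)$ and radii $r_k/100$, where $r_k:=r(Y_k)$. We choose a subordinate partition of unity with
\[
r_k|\nabla\varphi_k|+r_k^2|\nabla^2\varphi_k|+r_k^2|\partial_t\varphi_k|\leq C .
\]

Let $X_k:=X(y_k,t_k+r_k^2)$. After rescaling $Q_{2r_k}(X_k)$ to $Q_1$, the set $O_k$ lies in $Q^{1/10}$ at distance more than $\frac1{10}$ from the spine of $\ell^{X_k}$. By \eqref{eq:tangent} and Proposition~\ref{prop:off}, the flow is described on $O_k$ by some $f^k$. After rescaling the variables by $r_k$, the $C^{1,\alpha}$ norm of $f^k-\ell^{X_k}$ is at most $C\eps r_k^{1+\alpha}$. We define $f:=\sum_k\varphi_kf^k$ off $\Sigma$ and $f:=0$ on $\Sigma$.

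\emph{Step 3: Estimates.} Let $Y$ be a point with $r:=r(Y)$, and let $X\in\Sigma$ be the point with the same $y$ and $t$. If $r=0$, we set $P_Y:=\ell^X$. If $r>0$, we let $P_Y$ be the spatial first-order Taylor polynomial of $f$ at $Y$.

In the latter case, on the parabolic ball of radius $cr$ around $Y$ we write $f-\ell^X=\sum_k\varphi_k(f^k-\ell^X)$. By \eqref{eq:jets} and Step 2, the rescaled $C^{1,\alpha}$ norm of this function is at most $C\eps r^{1+\alpha}$. This gives $|\nabla P_Y-\nabla\ell^X|\leq C\eps r^\alpha$ as well as
\begin{equation}\label{eq:taylor}
|f(Y')-P_Y(Y')|\leq C\eps|Y-Y'|^{1+\alpha}
\end{equation}
for $|Y-Y'|\leq cr$. If instead $R:=|Y-Y'|>cr$, let $X'\in\Sigma$ correspond to $Y'$. Then $r(Y')+|X-X'|\leq CR$. Each of the differences $f-\ell^{X'}$, $\ell^{X'}-\ell^X$ and $\ell^X-P_Y$ is at most $C\eps R^{1+\alpha}$ at $Y'$. So \eqref{eq:taylor} holds in all cases, including $r=0$.

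Together with \eqref{eq:tangent}, this proves $\|f-\ell\|_{C^{1,\alpha}}\leq C\eps$. In particular the $\nabla f_i$ are affinely independent, and $f$ describes the flow off $\Sigma$ by Lemma~\ref{lem:glue}. The time slices of $\Sigma$ have dimension $d-m\leq d-2$, so they are negligible for $\chi$ and for almost every $\mu_t$. On $\Sigma$ we have $\nabla f=\nabla\ell^X$, which gives the angle condition there.
\end{proof}

\subsection{Proof of the consequences}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
Consider weak flows on $B_{R_n}\times[0,R_n^2)$, with $R_n\to\infty$ and uniformly bounded area ratios. Suppose that their initial slices converge to a simplex cone $\ell$. We claim that any given point $(x,t)$ with $t>0$ is regular for large $n$.

After a translation, $0\in S$. Fix $r$ with $(x,t)\in Q_r(0,r^2)$. By \eqref{eq:e}, the initial excess tends to zero in each ball $B_R$, and the excess in $B_R$ at later times is bounded independently of $R$. Proposition~\ref{prop:forward} with $s=r^2/R^2$ gives
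\[
\limsup_{n\to\infty}\E(Q_r(0,r^2)|\ell)\leq Ce^{-cR^2/r^2}\qquad\text{for all }R\geq2r .
\]
Hence this excess tends to zero, and the claim follows from Theorem~\ref{thm:main}. Part a) is a special case, as the area ratios are bounded by (B1).

For b), suppose that $(x_n,t_n)$ are singular points with $t_n\downarrow0$. The area ratios are bounded initially, and hence at all times by (B1). We rescale about $(x_n,0)$ by $\sqrt{t_n}$. The $x_n$ lie at bounded distance from the support of $\mu_0$ by (B1), so we may assume $x_n\to x_0$. Let $f$ describe the initial data near $x_0$.

For any three components that are largest at $x_0$, the differences of their gradients sum to zero, and so do the corresponding unit normals. These differences therefore have equal lengths, so the gradients of the largest components form a regular simplex. Along a subsequence, the rescaled initial slices thus converge to the simplex cone formed by those $i$ for which $\max_jf_j(x_n)-f_i(x_n)=O(\sqrt{t_n})$, or to a single phase with zero measure. In the first case $(x_n,t_n)$ is regular by the claim. In the second case it lies outside the support of the flow by (B1). Both are contradictions.
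\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
Regular points form an open set. By White's stratification theorem \cite{White}, every point outside a set of parabolic Hausdorff dimension at most one has a tangent flow which is either static or invariant under a two-dimensional space of translations. In both cases, this tangent flow is a fixed stationary integral cone for $t<0$. It remains to show that such a point is regular if $0<\Theta<2$.

By \cite{AllardAlmgren}, the link of the cone is a finite geodesic net in the unit sphere. Since all its densities are less than two, it has multiplicity one and only triple junctions. Its length is $2\pi\Theta<4\pi$. There are ten nets with angles of $120^\circ$, see \cite{Heppes,Taylor}. Three of them are the links of the simplex cones. The triangular prism has length $3\pi+12\arcsin\frac13>4\pi$. In the other six, all cells have at least four sides and hence area at most $2\pi/3$. The isoperimetric inequality on the sphere then bounds the length of the net from below by $2\sqrt5\,\pi>4\pi$. So the cone is a plane, a triple line or a tetrahedral junction.

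Consider the rescaled flows near $t=-1$. By (B2), on each compact subset of an open cell they eventually consist of a single phase, and near interior points of the faces they are smooth with multiplicity one. By our hypothesis, adjacent cells carry different phases. Any two cells of a simplex cone are adjacent. Along a subsequence, the slices at $t=-1$ therefore converge to $(\chi^\ell,\mu^\ell)$ for a simplex cone $\ell$, and Theorem~\ref{thm:slice}a) applies.

Finally, the projection to the time axis of a set of parabolic dimension at most one has Hausdorff dimension at most $\frac12$.
\end{proof}

\end{document}
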